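# Sharp, dimension-free stability of the reverse isoperimetric inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in Ball's reverse isoperimetric inequality controls the volume distance to a simplex linearly, with a constant independent of the dimension. The same holds for symmetric bodies and the cube. The linear order is optimal. The best earlier estimates had exponents 1/4 and 1/3, and constants superexponential in the dimension. The proof rests on a stability theorem for the Brascamp–Lieb inequality, obtained through its entropic dual. As a second application we determine the maximal $k$-dimensional sections of $B_p^n$ for $p>2$, and its minimal projections for $p<2$, whenever $n/k\ge C/|1-2/p|$.

## 1. Results

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. We write $|K|$ for volume, $S(K)$ for surface area, and $\operatorname{ir}(K)=S(K)^n/|K|^{n-1}$.

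### 1.1 Reverse isoperimetry

A convex body $K\subset\mathbb R^n$, $n\ge2$, is in *John position* if its largest inscribed ellipsoid is the unit ball. Let $\Delta_n$ be a regular simplex circumscribed about that ball, and let $Q_n=[-1,1]^n$. For $K$ in John position, Ball [2] proved
$$\frac{\operatorname{ir}(K)}{\operatorname{ir}(\Delta_n)}\le\frac{|K|}{|\Delta_n|}\le1. \tag{1}$$
The first inequality is the bound $S(K)\le n|K|$. If $K=-K$, then (1) holds with $Q_n$ in place of $\Delta_n$. Barthe [3] settled the equality cases.

Stability is measured by
$$d_{\rm vol}(K,L)=\inf\{|K\triangle L'|/|K| : L'\text{ an affine image of }L,\ |L'|=|K|\}.$$
Suppose $\operatorname{ir}(K)$ is at least $1-\varepsilon$ times its maximum. To my knowledge, the best previous results for $n\ge3$ are:

- Böröczky and Hug [6]: $d_{\rm vol}(K,\Delta_n)\le n^{O(n)}\varepsilon^{1/4}$.
- Böröczky, Fodor and Hug [5], for symmetric $K$: $d_{\rm vol}(K,Q_n)\le n^{O(n^3)}\varepsilon^{1/3}$.

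These papers obtain the linear order in the plane and leave the optimal order open for $n\ge3$. We settle this question, and also remove the dependence on $n$.

**Theorem 1.** There are absolute constants $\varepsilon_0,c,C>0$ such that the following holds for every $K\subset\mathbb R^n$ in John position and $0\le\varepsilon\le\varepsilon_0$.

(a) If $|K|\ge(1-\varepsilon)|\Delta_n|$, then $K$ lies in a simplex of volume at most $(1+C\varepsilon)|K|$.

(b) If $K=-K$ and $|K|\ge(1-\varepsilon)|Q_n|$, then $K$ lies in a parallelepiped of volume at most $(1+C\varepsilon)|K|$.

Consequently, every $K$ in John position satisfies
$$\operatorname{ir}(K)\le\bigl(1-c\,d_{\rm vol}(K,\Delta_n)\bigr)\operatorname{ir}(\Delta_n),$$
and the same holds with $Q_n$ if $K=-K$. The exponent 1 of $d_{\rm vol}$ is optimal in every dimension.

For symmetric bodies we also obtain stability at the scale of $n$-th roots, where $|K|/|Q_n|$ may be exponentially small.

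**Theorem 2.** Let $K=-K$ be in John position, with $|K|^{1/n}\ge2(1-\varepsilon)$ and $0<\varepsilon\le\frac12$. Then $K$ lies in a parallelepiped $Q$ with
$$(|Q|/|K|)^{1/n}\le1+C\varepsilon\log(1/\varepsilon).$$

### 1.2 Sections and projections of $\ell_p$ balls

Write $n=mk+r$ with $0\le r<k$, and put $N(n,k)=m^{k-r}(m+1)^r$. A *balanced block subspace* of $\mathbb R^n$ is spanned by $k$ vectors with entries in $\{0,\pm1\}$ whose supports partition the coordinates into sets of size $m$ or $m+1$.

The Brascamp–Lieb inequality and its reverse identify the maximal $k$-dimensional sections of $B_p^n$ for $p>2$, and the minimal projections for $p<2$, when $k$ divides $n$ (Ball [1], Barthe [3, 4]; see [14]). For the cube, Ball [1] also treated $n\le2k$, Ivanov and Tsiutsiurupa [10] treated $k=2$, and Ky [11] recently settled all $n$ and $k$. For finite $p$, maximal hyperplane sections were found by Eskenazis, Nayar and Tkocz [9] for large $p$, and by Brazitikos and Eskenazis [7] down to the sharp dimension-free threshold.

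**Theorem 3.** Let $p\in[1,\infty]\setminus\{2\}$ and $\gamma=|1-2/p|$. Suppose $n\ge Ck/\gamma$, and let $E\subset\mathbb R^n$ be a $k$-dimensional subspace.

(a) If $p>2$, then $|B_p^n\cap E|\le N(n,k)^{1/2-1/p}|B_p^k|$.

(b) If $p<2$, then $|P_EB_p^n|\ge N(n,k)^{1/2-1/p}|B_p^k|$.

In both cases equality holds exactly for balanced block subspaces.

Conversely, if $p>2$, $k\nmid n$ and $k<n\le ck/(p-2)$, then balanced block subspaces do not give maximal sections.

The case $p=\infty$ is contained in [11]. For finite $p$ and $k\nmid n$, part (a) appears to be new, as does (b) for $1<p<2$. The threshold in (a) has the right order as $p\downarrow2$. We do not identify the extremal subspaces below it.

### 1.3 Method

The starting point is the duality between Brascamp–Lieb inequalities and entropy inequalities, due to Carlen and Cordero-Erausquin [8] and developed by Liu, Courtade, Cuff and Verdú [12]. In [12] one normalizes the integrand to a probability measure, identifies the slack as a sum of relative entropies, and argues on the entropy side, where conditioning is available. We keep that slack and use conditioning to show that most planar marginals of the measure are nondegenerate.

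Each such marginal forces a loss in Barthe's transport proof [3]. Quantifying the determinant step of that proof is the approach of [5, 6]. Our determinant estimate involves only pairs of vectors, which is why the dimension disappears. Related stability and divisibility questions for Gaussian maxima are studied in [15].

## 2. Notation and quoted results

An *isotropic system* in $\mathbb R^d$ is a finite family of unit vectors $u_i$ and weights $c_i>0$ with $\sum c_iu_iu_i^T=I$. Put $t_{ij}=\langle u_i,u_j\rangle^2$. Then
$$\sum_i c_i=d,\qquad \sum_i c_it_{ij}=1\quad\text{for every }j.$$
Define
$$\eta_j=\sum_i c_it_{ij}(1-t_{ij})\le1,\qquad \eta=\sum_jc_j\eta_j .$$
Thus $\eta=0$ exactly when the $u_i$ lie on $d$ orthogonal lines.

We write $h$ for differential entropy and $D$ for relative entropy. Besides John's theorem and standard entropy inequalities, we use the following facts.

**(BL)** For integrable $f_i\ge0$, we have $\int\prod f_i(\langle x,u_i\rangle)^{c_i}dx\le\prod(\int f_i)^{c_i}$ [1, 3].

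**(EBL)** For a random vector $X$ with a log-concave density, $h(X)\le\sum c_ih(\langle X,u_i\rangle)$. This is the dual form of (BL) [8, 12].

**(LC)** Marginals and conditional laws of log-concave densities are log-concave. A real log-concave $Y$ satisfies $\mathbb EY^2\le C(\mathbb E|Y|)^2$. A log-concave density on $\mathbb R^2$ with mean zero and identity covariance is at least $c$ on the disc of radius $1/9$ about the origin [13, §5].

For a log-concave probability density $f$ on $\mathbb R$, let $T_f$ be the increasing map that sends $f$ to the standard Gaussian density $\varphi$. It is $C^1$ on the interior of the support, and $\varphi(T_f)T_f'=f$. Put $a_f=\log T_f'$. Where $f$ is differentiable,
$$a_f'=T_fT_f'+(\log f)'. \tag{2}$$

For the exponential density $e^{-y}\mathbf 1_{y>0}$ we have $T'=\mathsf M(T)$, where $\mathsf M(x)=\int_0^\infty e^{-xs-s^2/2}ds$. Hence $a_{\exp}'=\mathsf M'(T)$. Since $\mathsf M$ is strictly decreasing and convex, $|a_{\exp}'|$ is positive and decreasing on $(0,\infty)$.

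## 3. Stability of the Brascamp–Lieb inequality

Fix $M\ge1$ and $0<\lambda\le1$. A function $a$ has *property $A(M,\lambda)$* if it is $C^1$ on $(0,1/M]$ and satisfies $|a'(y)|\ge\lambda y$ there.

**Theorem 4.** Let $(u_i,c_i)$ be isotropic in $\mathbb R^d$. Let $f_i$ be log-concave probability densities with $f_i\le M$ and $\int e^{|y|/M}f_i\le M$. Assume one of the following:

- every $f_i$ is even and $a_{f_i}$ has property $A(M,\lambda)$;
- every $f_i$ is the exponential density, and $\lambda=1$.

Then
$$Z:=\int_{\mathbb R^d}\prod_i f_i(\langle x,u_i\rangle)^{c_i}\,dx\le\exp(-\kappa\lambda^2\eta),$$
where $\kappa>0$ depends only on $M$.

We need two lemmas. Put $\omega(x)=e^{-x}-1+x$, and for a real vector $a=(a_i)$ define
$$J(a)=\log\det\Bigl(\sum_i c_ie^{a_i}u_iu_i^T\Bigr)-\sum_ic_ia_i .$$

**Lemma 5.** $J(a)\ge\frac12\sum_{i,j}c_ic_jt_{ij}\,\omega(|a_i-a_j|)$.

*Proof.* For $s\in\mathbb R$ put $a_i^s=\min(a_i,s)$, $q_i=e^{a_i^s-s}$ and $B=\sum c_iq_iu_iu_i^T$. The continuous function $s\mapsto J(a^s)$ equals $0$ for $s\le\min a_i$ and $J(a)$ for $s\ge\max a_i$. Since $B^{-1}-I\succeq I-B$, for $s\notin\{a_i\}$ we have
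$$\frac d{ds}J(a^s)=\sum_{j:a_j>s}c_j\bigl(\langle B^{-1}u_j,u_j\rangle-1\bigr)\ge\sum_{j:a_j>s}\ \sum_{i:a_i<s}c_ic_jt_{ij}\bigl(1-e^{a_i-s}\bigr).$$
Integrate in $s$. A pair with $a_i<a_j$ contributes $c_ic_jt_{ij}\,\omega(a_j-a_i)$. ∎

**Lemma 6.** Let $(Y,Y')$ have a log-concave density on $\mathbb R^2$, with $\operatorname{Var}Y\ge1/M$ and $\mathbb EY^2\le M$. Put $\sigma^2=\min_s\operatorname{Var}(Y-sY')$. Assume one of the following:

- $\mathbb EY=0$ and $a$ has property $A(M,\lambda)$;
- $Y>0$, $a=a_{\exp}$ and $\lambda=1$.

Then for every measurable $\psi$,
$$\mathbb E\,\omega(|a(Y)-\psi(Y')|)\ge c(M)\lambda^2\sigma^2.$$

*Proof.* Let $U$ be $Y'$ standardized. Write $Y=\mathbb EY+bU+\sigma V$, where $(U,V)$ has mean zero and identity covariance. Then $b^2+\sigma^2=\operatorname{Var}Y$.

Put $\rho=\min(1/9,M^{-3/2})$. The disc with centre $\frac\rho2(b,\sigma)/\sqrt{\operatorname{Var}Y}$ and radius $\rho/4$ contains an axis-parallel square of side $\rho/4$. By (LC), the density of $(U,V)$ is at least $c$ on this square.

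On the square we have $\rho/(4\sqrt M)\le Y\le1/M$ in the first case, and $0<Y\le2\sqrt M$ in the second. In both cases $|a'(Y)|\ge c_1\lambda$ there, with $c_1=c_1(M)$.

On each segment of the square with $U$ fixed, $a(Y)-\psi(Y')$ is therefore monotone in $V$, with derivative at least $c_1\lambda\sigma$ in absolute value. So its absolute value is at least $c_1\lambda\sigma\rho/16$ on at least half of the segment. Finally, $\lambda\sigma\le\sqrt M$, and $\omega(x)/x^2$ is bounded below on bounded subsets of $(0,\infty)$. ∎

**Proof of Theorem 4.** We may assume $Z>0$. Put $\delta=-\log Z$. Let $X$ have the log-concave density $Z^{-1}\prod f_i(\langle x,u_i\rangle)^{c_i}$. Set $Y_i=\langle X,u_i\rangle$ and $D_i=D(Y_i\|f_i)$.

*Step 1: the duality identity.* We have $h(X)=\log Z-\sum c_i\mathbb E\log f_i(Y_i)$ and $-\mathbb E\log f_i(Y_i)=h(Y_i)+D_i$. Hence
$$\delta=\Bigl[\sum_ic_ih(Y_i)-h(X)\Bigr]+\sum_ic_iD_i. \tag{3}$$
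By (EBL), it follows that $\sum c_iD_i\le\delta$.

*Step 2: there are few directions of small variance.* Put $\tau=1/(2\pi e^4M^2)$. Let $P$ be the spectral projection of $\operatorname{Cov}X$ onto the eigenvalues below $\tau$, and let $\ell=\operatorname{tr}P$. We claim that
$$\ell\le\delta. \tag{4}$$

Put $q_i=|Pu_i|^2$, so that $\sum c_iq_i=\ell$. The vectors $(I-P)u_i/\sqrt{1-q_i}$ with $q_i<1$, with weights $c_i(1-q_i)$, are isotropic in $\ker P$. Apply (EBL) to $(I-P)X$ conditionally on $PX$. The chain rule gives
$$\begin{aligned}h(X)&\le h(PX)+\sum_{q_i<1}c_i(1-q_i)\Bigl[h(Y_i\mid PX)-\tfrac12\log(1-q_i)\Bigr]\\&\le\frac\ell2\log(2\pi e\tau)+\sum_ic_i(1-q_i)h(Y_i)+\frac\ell2 .\end{aligned}$$
Here we used the Gaussian bound on $h(PX)$, the fact that conditioning reduces entropy, and $-(1-q)\log(1-q)\le q$.

Insert this in (3), and use $h(Y_i)+D_i\ge-\log M$:
$$\delta\ge\sum_ic_iq_i\bigl(h(Y_i)+D_i\bigr)-\frac\ell2\log(2\pi e^2\tau)\ge-\frac\ell2\log(2\pi e^2M^2\tau)=\ell .$$

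*Step 3: bad pairs have small weight.* Give the ordered pair $(i,j)$ the weight $c_ic_jt_{ij}(1-t_{ij})$, so the total weight is $\eta$. Only pairs with $t_{ij}<1$ matter. For these, let $\Pi_{ij}$ be the orthogonal projection onto $\operatorname{span}(u_i,u_j)$. Call $(i,j)$ *good* if
$$D_i\le1\quad\text{and}\quad\operatorname{tr}(P\Pi_{ij})\le\tfrac12.$$

The pairs with $D_i>1$ have weight at most $\sum_{D_i>1}c_i\le\delta$. Next,
$$(1-t_{ij})\operatorname{tr}(P\Pi_{ij})=q_i+q_j-2\langle u_i,u_j\rangle\langle Pu_i,Pu_j\rangle\le2(q_i+q_j).$$
Multiplying by $c_ic_jt_{ij}$ and summing gives at most $4\ell$. By Markov's inequality and (4), the pairs with $\operatorname{tr}(P\Pi_{ij})>\frac12$ have weight at most $8\delta$. Thus the good pairs have weight at least $\eta-9\delta$.

Let $(i,j)$ be good. Every $x\in\operatorname{span}(u_i,u_j)$ satisfies $|Px|^2\le|x|^2/2$, and hence $\operatorname{Var}\langle X,x\rangle\ge\tau|x|^2/2$. Therefore
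$$\operatorname{Var}Y_i\ge\tau/2,\qquad \min_s\operatorname{Var}(Y_i-sY_j)\ge\tau(1-t_{ij})/2 .$$
The variational formula for relative entropy gives $\mathbb E|Y_i|/M\le D_i+\log M$, so $\mathbb EY_i^2\le C(M)$ by (LC). In the even case, $\mathbb EY_i=0$. Lemma 6, applied with a larger constant depending only on $M$, yields
$$\mathbb E\,\omega\bigl(|a_{f_i}(Y_i)-a_{f_j}(Y_j)|\bigr)\ge c(M)\lambda^2(1-t_{ij}). \tag{5}$$

*Step 4: transport.* On the interior of the support of $X$, put $T_i=T_{f_i}(\langle x,u_i\rangle)$ and $a_i(x)=a_{f_i}(\langle x,u_i\rangle)$. Define $\Theta(x)=\sum c_iT_iu_i$.

The derivative $D\Theta=\sum c_ie^{a_i}u_iu_i^T$ is positive definite on a convex domain, so $\Theta$ is injective. Isotropy gives $|\Theta|^2\le\sum c_iT_i^2$. Consequently
$$1\ge\int(2\pi)^{-d/2}e^{-|\Theta|^2/2}\det D\Theta\ge\int e^{J(a(x))}\prod_i\bigl(\varphi(T_i)e^{a_i}\bigr)^{c_i}dx=Z\,\mathbb Ee^{J(a(X))}.$$
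By Jensen's inequality, Lemma 5 and (5),
$$\delta\ge\mathbb EJ(a(X))\ge c(M)\lambda^2(\eta-9\delta).$$
Since $\lambda\le1$, rearranging proves the theorem. ∎

## 4. Isotropic systems with small $\eta$

**Lemma 7.** For every isotropic system in $\mathbb R^d$ there are disjoint index sets $N_1,\dots,N_L$, with $L\le d$, and signs $\sigma_i$ such that the following holds. Put
$$\mu_l=\sum_{i\in N_l}c_i,\qquad w_l=\sum_{i\in N_l}c_i\sigma_iu_i,\qquad A=\sum_l\frac{w_lw_l^T}{\mu_l}.$$

1. Each $N_l$ contains an index $j_l$ with $|\sigma_iu_i-u_{j_l}|\le1/40$ for all $i\in N_l$.
2. $\mu_l\ge3/4$ for every $l$, and $\sum_l|\mu_l-1|\le C\eta$.
3. $0\preceq A\preceq I$ and $\operatorname{tr}(I-A)\le C\eta$.

*Proof.* Measure angles between the lines $\mathbb Ru_i$, and write $\mu(N)=\sum_{i\in N}c_i$. Let $N(j)$ be the set of indices within angle $1/40$ of $j$, and $N^+(j)$ the set within angle $5\pi/12$. Put $b=1/\sin^2(1/40)$.

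Outside $N(j)$ we have $1-t_{ij}\ge1/b$. Inside $N^+(j)$ we have $t_{ij}\ge1/b$. Since $\sum_ic_it_{ij}=1$, it follows that
$$1-b\eta_j\le\sum_{i\in N(j)}c_it_{ij}\le\mu(N(j))\le\mu(N^+(j))\le1+b\eta_j. \tag{6}$$

Call $j$ *regular* if $b\eta_j\le1/4$. The other indices have total weight at most $4b\eta$.

Suppose two regular indices $i,j$ are within angle $\pi/3$. Then $N(i)$ and $N(j)$ each have weight at least $3/4$, and both lie in $N^+(j)$, which has weight at most $5/4$. So they meet, and the angle between $i$ and $j$ is at most $1/20$. Being within angle $\pi/3$ is therefore an equivalence relation on the regular indices.

In each class choose $j_l$ minimizing $\eta_j$. Put $N_l=N(j_l)$ and $\sigma_i=\operatorname{sign}\langle u_i,u_{j_l}\rangle$ for $i\in N_l$. These sets are disjoint and satisfy property 1.

Every $i\in N_l$ is either irregular or in the class of $j_l$, so $\eta_i\ge\eta_{j_l}$. Hence $\sum_l\eta_{j_l}\le\frac43\eta$. Together with (6), this gives property 2.

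The sets $N^+(j_l)$ cover the regular indices, so (6) gives $d\le L+C\eta$. If $L>d$, discard all but $d$ of the sets.

By Cauchy–Schwarz, $\langle w_l,x\rangle^2/\mu_l\le\sum_{i\in N_l}c_i\langle u_i,x\rangle^2$. Thus $A\preceq I$. Also
$$|w_l|\ge\langle w_l,u_{j_l}\rangle=\sum_{i\in N_l}c_i\sqrt{t_{ij_l}}\ge1-b\eta_{j_l},$$
so $|w_l|^2/\mu_l\ge1-3b\eta_{j_l}$. Summing gives $\operatorname{tr}A\ge d-C\eta$. ∎

Suppose now that $\eta$ is below a small absolute constant. Then $A\succeq\frac12I$, so $L=d$, and $\det A\ge1-C\eta$. Let $W$ be the matrix with columns $w_l$. Since $(\det W)^2=\det A\prod\mu_l$ and $WW^T\succeq\frac34A$, we obtain
$$|\det W|\ge1-C\eta,\qquad\|W^{-1}\|\le2,\qquad\prod_l\mu_l\le1+C\eta. \tag{7}$$

## 5. Proofs of Theorems 1 and 2

### The symmetric case

John's theorem gives an isotropic system in $\mathbb R^n$ with
$$K\subset K'=\{x:|\langle x,u_i\rangle|\le1\text{ for all }i\}.$$
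Take every $f_i$ uniform on $(-1,1)$, so that $Z=|K'|/2^n$. Here $T'\ge\sqrt{\pi/2}$, and (2) gives $a'(y)\ge\pi y/2$ for $y>0$. Theorem 4 yields
$$\eta\le C\log(2^n/|K|). \tag{8}$$
In the notation of Lemma 7, put $\bar u_l=w_l/\mu_l$. This is a convex combination of vectors $\pm u_i$, so $|\langle x,\bar u_l\rangle|\le1$ on $K$.

**Proof of Theorem 1(b).** By (8), $\eta\le C\varepsilon$. The parallelepiped $\{x:|\langle x,\bar u_l\rangle|\le1\text{ for all }l\}$ contains $K$. By (7), its volume is
$$2^n\prod_l\mu_l\big/|\det W|\le2^n(1+C\varepsilon).$$
Since $|K|\ge(1-\varepsilon)2^n$, the claim follows. ∎

**Proof of Theorem 2.** By (8), $\eta\le C\varepsilon n$. Let $\mathcal D$ be the largest absolute determinant of $n$ vectors chosen from the $\bar u_l$ and the $u_i$. Then $K$ lies in a parallelepiped of volume $2^n/\mathcal D$.

Apply Cauchy–Binet to
$$A+\varepsilon^2I=\sum_l\mu_l\bar u_l\bar u_l^T+\varepsilon^2\sum_ic_iu_iu_i^T,$$
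and group the terms by the number $s$ of vectors taken from the second sum. Since $L\le n$, $\sum c_i=n$ and $\prod\max(\mu_l,1)\le e^{C\eta}$,
$$\det(A+\varepsilon^2I)\le \mathcal D^2e^{C\eta}\sum_s\binom ns\frac{(\varepsilon^2n)^s}{s!}\le \mathcal D^2e^{C\eta}\sum_s\frac{(\varepsilon n)^{2s}}{s!^2}\le \mathcal D^2e^{C\eta+2\varepsilon n}.$$
On the other hand, $x+\varepsilon^2\ge\varepsilon^{2(1-x)}$ for $x\in[0,1]$, by weighted AM–GM. Hence
$$\det(A+\varepsilon^2I)\ge\varepsilon^{2\operatorname{tr}(I-A)}\ge\varepsilon^{C\eta}.$$
Thus $\mathcal D^{1/n}\ge\exp(-C\varepsilon\log(1/\varepsilon))$, which proves the theorem. ∎

### The general case

**Proof of Theorem 1(a).** John's theorem gives unit vectors $v_i$ and weights $b_i>0$ with
$$\sum b_iv_iv_i^T=I,\qquad\sum b_iv_i=0,\qquad K\subset K'=\{y:\langle y,v_i\rangle\le1\text{ for all }i\}.$$
Following Ball [2], put $d=n+1$ and
$$u_i=\frac{(-\sqrt n\,v_i,\,1)}{\sqrt d},\qquad c_i=\frac dn\,b_i,\qquad z=\sum c_iu_i=(0,\sqrt d).$$
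This system is isotropic in $\mathbb R^d$, and $\langle z,u_i\rangle=1$ for all $i$.

For a convex body $H\subset\mathbb R^n$, let $\mathcal C(H)=\{(sy/\sqrt n,s):y\in H,\ s\ge0\}$. Integrating in $s$ gives
$$\int_{\mathcal C(H)}e^{-\langle x,z\rangle}dx=\frac{n!\,|H|}{n^{n/2}d^{d/2}}=\frac{|H|}{|\Delta_n|}. \tag{9}$$
Moreover $\mathcal C(K')=\{x:\langle x,u_i\rangle\ge0\text{ for all }i\}$. With exponential $f_i$ we therefore have $Z=|K'|/|\Delta_n|$. In the notation of Section 3, $\delta\le2\varepsilon\le1$, and Theorem 4 gives $\eta\le C\varepsilon$. Apply Lemma 7.

*All signs $\sigma_i$ are positive.* Let $|\xi|\le\frac12$. By (BL), and since $-\log(1-x)\le x+x^2$ for $|x|\le\frac12$,
$$\mathbb Ee^{\langle X,\xi\rangle}\le e^\delta\prod_i(1-\langle\xi,u_i\rangle)^{-c_i}\le\exp\bigl(\delta+\langle z,\xi\rangle+|\xi|^2\bigr).$$
Suppose $|u_i+u_j|\le1/20$ for some $j$, and take $\xi=10(u_i+u_j)$. As $Y_j\ge0$, we get $\mathbb Ee^{10Y_i}\le e^{22}$. Hence $\mathbb P(Y_i>3)\le e^{-8}$. The exponential law gives this event probability $e^{-3}$, so Pinsker's inequality yields $D_i\ge1/250$. By (3), the indices $i$ that have such a partner $j$ have total weight at most $250\delta$.

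If both signs occurred in some $N_l$, every index in $N_l$ would have such a partner. This would give $3/4\le250\delta$, which is false for small $\varepsilon_0$. Since $\sigma_{j_l}=1$, all signs are positive.

*Construction of the simplex.* Let $e=z-\sum_lw_l$. This is the sum of $c_iu_i$ over the indices outside $\bigcup N_l$, so
$$|e|\le d-\sum_l\mu_l\le C\eta.$$
Put $w_1'=w_1+e$, and $w_l'=w_l$ for $l>1$. By (7), the matrix $W'$ with these columns satisfies
$$|\det W'|=|\det W|\,\bigl|1+(W^{-1}e)_1\bigr|\ge1-C\eta .$$
Each $w_l'$ is a nonnegative combination of the $u_i$, and $\sum w_l'=z$. Hence the simplicial cone $\{x:\langle x,w_l'\rangle\ge0\text{ for all }l\}$ contains $\mathcal C(K')$, and $\langle x,z\rangle>0$ at each of its nonzero points. It therefore equals $\mathcal C(\Delta)$ for a simplex $\Delta\supset K$. By (9),
$$\frac{|\Delta|}{|\Delta_n|}=\int_{\mathcal C(\Delta)}e^{-\sum_l\langle x,w_l'\rangle}dx=\frac1{|\det W'|}\le1+C\varepsilon .$$
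Since $|K|\ge(1-\varepsilon)|\Delta_n|$, the claim follows. ∎

### The isoperimetric statement and its sharpness

Put $\varepsilon=1-\operatorname{ir}(K)/\operatorname{ir}(\Delta_n)$. If $\varepsilon\le\varepsilon_0$, then (1) and part (a) give a simplex $\Delta\supset K$ with $|\Delta|\le(1+C\varepsilon)|K|$. Shrink $\Delta$ about one of its points to volume $|K|$. The result and $K$ both lie in $\Delta$, so $d_{\rm vol}(K,\Delta_n)\le2C\varepsilon$. If $\varepsilon>\varepsilon_0$, use $d_{\rm vol}\le2$. The symmetric case is identical.

For sharpness, fix $n$, a unit facet normal $v$ of $\Delta_n$, and a unit vector $v'\perp v$. For small $\theta>0$ let
$$K_\theta=\Delta_n\cap\{x:\langle x,v\rangle\cos\theta+|\langle x,v'\rangle|\sin\theta\le1\}.$$
This body is in John position, and all its facets touch the unit ball. So $S(K_\theta)=n|K_\theta|$, and its deficit is $1-|K_\theta|/|\Delta_n|=O(\theta)$.

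Over a fixed small ball in $v^\perp$, the upper boundary of $K_\theta$ is the graph of $1-\theta|\langle y,v'\rangle|+O(\theta^2)$. Simplices that nearly attain $d_{\rm vol}(K_\theta,\Delta_n)$ converge to $\Delta_n$ as $\theta\to0$. Their upper boundary over this ball is therefore the graph of an affine function. The function $|\langle y,v'\rangle|$ has positive $L^1$ distance from the affine functions on the ball, so $d_{\rm vol}(K_\theta,\Delta_n)\ge c(n)\theta$.

For the cube, make the same cut at two opposite facets. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

Fix $m=\lfloor n/k\rfloor$. Put $\alpha=\log(1+1/m)$, $\beta=\log m-\alpha m$, and
$$g(x)=\log x-\alpha x-\beta .$$
The concave function $g$ vanishes at $m$ and $m+1$ and is negative outside $[m,m+1]$. Also $\log N(n,k)=\alpha n+\beta k$. Balanced block subspaces give equality in (a) and (b) by direct computation. Under the hypothesis $n\ge Ck/\gamma$, we may assume $m\ge5$.

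For an isotropic system, write $H=\sum c_i\log(1/c_i)$.

**Lemma 8.** Let $m\ge5$. Every isotropic system of $n'$ vectors in $\mathbb R^k$ satisfies
$$H\le\alpha n'+\beta k+2\eta/m .$$
If $\eta=0$ and equality holds, then the vectors lie on $k$ orthogonal lines, each carrying $m$ or $m+1$ vectors of equal weight.

*Proof.* Put $x_i=1/c_i$, so that $H-\alpha n'-\beta k=\sum c_ig(x_i)$. Let $\tilde g\ge g$ equal $g$ up to $m+1$ and follow the tangent line afterwards. Put
$$y_j=\sum_it_{ij}=\sum_i(c_it_{ij})x_i.$$
By concavity,
$$\sum_ic_i\tilde g(x_i)=\sum_jc_j\sum_ic_it_{ij}\tilde g(x_i)\le\sum_jc_j\tilde g(y_j).$$

We have $\tilde g\le0$ outside $[m,m+1]$, and $\tilde g(y)\le(y-m)(m+1-y)/(2m^2)$ inside it. Let $B$ be a sum of independent Bernoulli variables with means $t_{ij}$, for fixed $j$. Since $\mathbb E(B-m)(B-m-1)\ge0$,
$$(y_j-m)(m+1-y_j)\le\operatorname{Var}B=\sum_it_{ij}(1-t_{ij}).$$
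Combining these estimates gives
$$\sum_ic_ig(x_i)\le\sum_i\Bigl[\frac{\eta_i}{2m^2}-c_i(\tilde g-g)(x_i)\Bigr].$$

If $x_i\le2(m+1)$, the bracket is at most $(m+1)c_i\eta_i/m^2\le2c_i\eta_i/m$. Otherwise put $w=x_i/(m+1)>2$. Then
$$c_i(\tilde g-g)(x_i)=\frac{w-1-\log w}{(m+1)w}\ge\frac{1-\log2}{2(m+1)}\ge\frac1{2m^2},$$
so the bracket is nonpositive. This proves the inequality.

If $\eta=0$, the weights on each of the $k$ lines sum to 1. With $d_l$ vectors on line $l$, we have $H\le\sum\log d_l\le\alpha n'+\beta k$. The equality statement follows. ∎

Let $f_p(y)=e^{-|y|^p}/(2\Gamma(1+1/p))$, and let $f_\infty$ be uniform on $(-1,1)$. Write $T=T_{f_p}$ and $a=a_{f_p}$.

**Lemma 9.** There is an absolute $M$ such that property $A(M,\gamma/2)$ holds for $a$ when $p>2$, and for $\log(T^{-1})'$ when $1\le p<2$.

*Proof.* The case $p=\infty$ was treated in Section 5. For finite $p$ and $y>0$, (2) gives
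$$a'=TT'-py^{p-1},\qquad T'(0)^2=\frac{\pi}{2\Gamma(1+1/p)^2}.$$

Let $p>2$. Log-convexity of $\Gamma$ gives $\Gamma(1+1/p)\le(\pi/4)^{1/p}$, so $T'(0)^2\ge2e^{-\gamma/4}$. For $y\le1/e$ we have $py^{p-2}\le2e^{-(p-2)/2}\le2e^{-\gamma}$. The derivative $a'$ is positive for small $y>0$. As long as $T'\ge T'(0)$ on $[0,y]$, we get
$$a'(y)\ge2(e^{-\gamma/4}-e^{-\gamma})y\ge\gamma y/2 .$$
By continuity this persists on $(0,1/e]$.

Let $1\le p<2$. Then $T'(0)^2\le2$. For $y\le e^{-2}$ we have $py^{p-2}\ge p+2(2-p)\ge2+\gamma$. The same continuity argument gives $T'\le\sqrt2$ and $a'(y)\le-\gamma y$ on $(0,e^{-2}]$. With $U=T^{-1}$, it follows that
$$(\log U')'(x)=-a'(U)U'\ge\gamma x/2\qquad\text{for }0<x\le T(e^{-2}).$$
Finally, $T(e^{-2})\ge c$ because $T'\ge\sqrt{2\pi}f_p$. ∎

### Sections

For a spanning family $V=(v_1,\dots,v_{n'})$ in $\mathbb R^k$, define
$$K_V=\{x:\|(\langle x,v_i\rangle)_i\|_p\le1\},\qquad R(V)=\frac{|K_V|}{|B_p^k|}\det\Bigl(\sum v_iv_i^T\Bigr)^{1/2}.$$
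Then $R(V)=|B_p^{n'}\cap E|/|B_p^k|$, where $E$ is the image of $x\mapsto(\langle x,v_i\rangle)_i$. So we may normalize $\sum v_iv_i^T=I$. Write the nonzero vectors as $v_i=\sqrt{c_i}\,u_i$; they form an isotropic system. The formula $\int e^{-\|x\|_K^p}dx=\Gamma(1+k/p)|K|$ gives
$$R(V)=\int\prod_if_p\bigl(c_i^{1/2-1/p}\langle x,u_i\rangle\bigr)^{c_i}dx .$$
This also holds for $p=\infty$. After rescaling $x$, it becomes
$$\log R(V)=(\tfrac12-\tfrac1p)H+\log Z. \tag{10}$$
Here $Z\le1$ is the Brascamp–Lieb integral of the densities $f_i(y)=s_if_p(s_iy)$, with $s_i=(mc_i)^{1/2-1/p}$.

Let $p>2$. Keeping $m$ and $k$ fixed, maximize
$$\Phi(V)=\frac2\gamma\log R(V)-\alpha n'-\beta k$$
over all $n'$ and all $V$. By (10), $\Phi\le k\,g(n'/k)$, which tends to $-\infty$ as $n'\to\infty$. By compactness of Grassmannians, a maximizer exists. Block subspaces show that its value is at least 0.

We compare a normalized maximizer with two modifications, in the spirit of [10].

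- Deleting $v_i$ can only enlarge $K_V$, and it multiplies the determinant by $1-c_i$. Hence $c_i\ge1-e^{-\alpha\gamma}\ge\gamma/(m+1)$. In particular, no $v_i$ is zero.
- Replacing $v_i$ by two copies of $2^{-1/p}v_i$ preserves $K_V$, and it multiplies the determinant by $1+(2^\gamma-1)c_i$. Hence $c_i\le(e^{\alpha\gamma}-1)/(2^\gamma-1)\le2/m$.

So $(\gamma/2)^{\gamma/2}\le s_i\le\sqrt2$, and all $s_i$ lie in $[\frac12,2]$. By Lemma 9, Theorem 4 applies with an absolute $M$ and $\lambda=\gamma/8$. Together with (10) and Lemma 8, it gives
$$0\le\Phi\le H-\alpha n'-\beta k-c\gamma\eta\le(2/m-c\gamma)\eta .$$
If $m\gamma$ exceeds an absolute constant, this forces $\eta=0$, $\Phi=0$, and equality in Lemma 8. Thus $\Phi\le0$ for every $V$, with equality only for block subspaces whose blocks have size $m$ or $m+1$. This proves (a).

### Projections

Let $1\le p<2$. Write the nonzero projections of the coordinate vectors onto $E$ as $v_i=\sqrt{c_i}\,u_i$, and let $n'\le n$ be their number. Put $L=P_EB_p^n$, $U=T^{-1}$, and
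$$\Theta(x)=\sum_ic_i^{1/p}\,U(\langle x,u_i\rangle)\,v_i\qquad(x\in E).$$
Then $\|\Theta(x)\|_L^p\le\sum c_i|U(\langle x,u_i\rangle)|^p$. Also $D\Theta=\sum c_ie^{b_i}u_iu_i^T$, where
$$b_i(x)=\tfrac\gamma2\log c_i+\log U'(\langle x,u_i\rangle).$$
In particular $\Theta$ is injective. Substitute $y=\Theta(x)$ in $\int e^{-\|y\|_L^p}dy$ and use $f_p(U)U'=\varphi$. With $G$ standard Gaussian on $E$, this gives
$$\frac{|L|}{|B_p^k|}\ge e^{-\gamma H/2}\,\mathbb Ee^{J(b(G))}.$$
Apply Lemma 6 to the pairs $(\langle G,u_i\rangle,\langle G,u_j\rangle)$ with $t_{ij}<1$, for which $\sigma^2=1-t_{ij}$. With Lemmas 5 and 9, we obtain $\mathbb EJ(b(G))\ge c\gamma^2\eta$. Jensen's inequality and Lemma 8 now give
$$\frac2\gamma\log\frac{|L|}{|B_p^k|}\ge-\alpha n'-\beta k+(c\gamma-2/m)\eta\ge-\log N(n,k),$$
once $m\gamma$ exceeds an absolute constant. Equality forces $n'=n$, $\eta=0$, and equality in Lemma 8. This proves (b).

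### Failure below the threshold

Here $m\ge1$ is arbitrary, and we may assume $2<p\le3$. If $k\nmid n$, a balanced block subspace has blocks of both sizes $m$ and $m+1$. The quantity $R$ is multiplicative under direct sums, so it suffices to improve on one such pair of blocks.

Let $V_\theta\subset\mathbb R^2$ consist of $m$ copies of $e_1$, $m$ copies of $e_2$, and $(\cos\theta,\sin\theta)$. The block configuration is $V_0$. For independent $\xi_1,\xi_2$ with density $f_p$, put
$$\Psi(p,s)=\log\mathbb Ee^{-s|(\xi_1+\xi_2)/\sqrt2|^p}-\log\mathbb Ee^{-s|\xi_1|^p}.$$
The determinant in $R(V_\theta)$ does not depend on $\theta$. Hence
$$\log\frac{R(V_{\pi/4})}{R(V_0)}=\Psi(p,1/m).$$
The function $\Psi$ is smooth on $[\frac32,3]\times[0,1]$, and $\Psi(2,s)=\Psi(p,0)=0$. In particular $|\partial_p^2\Psi(p,s)|\le Cs$.

By (10), $\log R\le(\frac12-\frac1p)H$ for $p$ on both sides of 2, with equality at $p=2$. Therefore $\partial_p\log R=H/4$ at $p=2$.

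After normalization, passing from $V_0$ to $V_{\pi/4}$ replaces $m$ pairs of weights $(\frac1m,\frac1{m+1})$ by their averages and leaves the last weight unchanged. Since $(-x\log x)''\le-m$ on $(0,1/m]$, this increases $H$ by at least $1/(4(m+1)^2)$. Taylor's formula gives
$$\Psi(p,1/m)\ge\frac{p-2}{64m^2}-\frac{C(p-2)^2}{m}.$$
This is positive when $(p-2)m\le c$, which completes the proof of Theorem 3. ∎
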